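\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rec}{rec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
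\newcommand{\bC}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\oT}{\overline{T}}
\newcommand{\oW}{\overline{W}}
\newcommand{\kh}{\widehat{k}_\infty}

\title[Canonical subgroups and Selmer coranks]{Canonical subgroups and Selmer coranks of abelian varieties over cyclotomic $\Zp$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
According to conjectures of Mazur and Greenberg, the Mordell--Weil rank and the $p$-primary Selmer corank of an abelian variety remain bounded in the cyclotomic $\mathbb{Z}_p$-extension of a number field. We prove this, for odd $p$, for every principally polarized abelian variety over a real abelian field that has a group of rational points which is its canonical subgroup at all primes above $p$. The reduction need not be ordinary. As a consequence, when $p\ge5$, both conjectures hold for all elliptic curves over real abelian fields unramified at $p$ that are potentially supersingular above $p$ and have a point of order $p$ over $\mathbb{Q}^{\mathrm{ab}}$. We also prove them for a $p$-adically open set of Jacobians of curves $y^p=f(x)$. The three results come from one criterion, which compares Hodge--Tate periods modulo $p$ with the action of complex conjugation.
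\end{abstract}

\maketitle

\section{Introduction}

We fix once and for all an odd prime $p$. For a number field $F$, let $F_\infty$ be its cyclotomic $\Zp$-extension and let $F_{(n)}$ be the layer of degree $p^n$. We say that an abelian variety $A$ has \emph{bounded Selmer corank over $F_\infty$} if the $\Zp$-corank of $\Sel_{p^\infty}(A/F_{(n)})$ is bounded as $n\to\infty$. In that case $A(F_\infty)$ is finitely generated, because its torsion subgroup is finite (see \cite{Ribet} and the argument following \cite[Conjecture~1.8]{Greenberg}). The conjecture that $A(F_\infty)$ is always finitely generated goes back to Mazur \cite{Mazur}. For elliptic curves, Greenberg has conjectured that the Selmer corank is always bounded, whatever the reduction at $p$ (Conjecture~1.8 of \cite{Greenberg}).

Three methods have been used to study these conjectures. The first combines Euler systems with non-vanishing of $L$-values. By the works of Rubin \cite{Rubin}, Kato \cite{Kato04} and Rohrlich \cite{Rohrlich}, it settles the case where $A$ is a modular abelian variety defined over $\QQ$ and $F/\QQ$ is abelian. The second starts from a finiteness or non-vanishing hypothesis and propagates it up the tower. This is Mazur's control theorem at ordinary primes. At non-ordinary primes it was initiated by Perrin-Riou \cite{PR}, and has been developed by Kim \cite{Kim}, Im--Kim \cite{IK}, Lei--Ponsinet \cite{LP} and Lei--Lim \cite{LL}.

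The third method is descent at an Eisenstein prime. Let $E/\QQ$ be ordinary at $p$, with a Galois stable subgroup of order $p$ that is even and ramified at $p$. Using the theorem of Ferrero and Washington \cite{FW}, Greenberg showed that $\Sel_{p^\infty}(E/\QQ_\infty)$ is cofinitely generated over $\Zp$ (Proposition~5.10 of \cite{Greenberg}; see also \cite{GV}). This argument cannot work at a potentially supersingular prime. There, the Kummer condition over $F_\infty$ is vacuous \cite{CG} and the Selmer group over $F_\infty$ has infinite corank (Theorem~1.7 of \cite{Greenberg}). A descent that ignores the condition at $p$ only bounds the rank by a multiple of the degree; see Ellenberg \cite{Ellenberg} for Fermat Jacobians.

In this article, we extend the third method to non-ordinary primes. Given an embedding $\sigma:\Qbar\to\Cp$, let $W_\sigma\subset\Cp\otimes T_pA$ be the kernel of the Hodge--Tate map of $\sigma A$. We call a subgroup $\Phi\subset A[p]$ \emph{canonical at $\sigma$} if $W_\sigma$ reduces to $\Fpbar\otimes\Phi$. At an ordinary prime, the connected part of $A[p]$ is canonical. So is the Lubin--Katz canonical subgroup of a supersingular elliptic curve, whenever it exists (Lemma~\ref{lem:canonical}). See Remark~\ref{rk:Fargues} for higher dimensions.

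\begin{lthm}[Theorem~\ref{thm:canonical}]\label{thmA}
Let $F$ be a real abelian field, or a finite Galois $p$-extension of one. Let $A/F$ be an abelian variety with a polarization of degree prime to $p$. Suppose that some subgroup of $A(F)[p]$ is canonical at every $\sigma$. Then $A$ has bounded Selmer corank over $F_\infty$. In particular, $A(F_\infty)$ is finitely generated.
\end{lthm}

For a supersingular elliptic curve, the kernels of a $p$-isogeny and of its dual can both be canonical. We show that this is automatic when $p$ is not too ramified. The parity condition of the ordinary case then disappears.

\begin{lthm}[Theorem~\ref{thm:elliptic}]\label{thmB}
Let $p\ge5$ and let $F$ be a real abelian field in which $p$ has ramification index at most $p/3$. Let $E/F$ be an elliptic curve that has potentially supersingular reduction at all primes above $p$ and has a point of order $p$ over $\QQ^{\mathrm{ab}}$. Then $E$ has bounded Selmer corank over $L_\infty$ for every abelian number field $L\supset F$.
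\end{lthm}

For instance, Theorem~\ref{thmB} applies with $p=5$ to
\[
y^2+(1-t)xy-ty=x^3-tx^2
\]
for every integer $t\equiv3\pmod{25}$ of every real abelian field unramified at $5$ (Remark~\ref{rk:example}). These curves are in general not defined over $\QQ$, and nothing is assumed about their Selmer groups or $L$-functions.

Our third result concerns Jacobians of cyclic covers of the line. For each $p$, it gives examples of arbitrarily large dimension that are Zariski dense in a family with $d-1$ moduli. We write $v$ for the valuation of $\Cp$ with $v(p)=1$.

\begin{lthm}[Theorem~\ref{thm:super}]\label{thmC}
Let $d\ge2$ and let $a_0,\dots,a_d$ be integers such that $p$ divides none of the $a_i$ and none of the sums $a_0+\dots+a_i$. There is a constant $M>0$ with the following property. Let $K$ be an abelian number field, and let $b,\alpha_1,\dots,\alpha_d\in K^\times$ satisfy $v(\sigma(\alpha_i/\alpha_{i+1}))\ge M$ for all $\sigma$ and all $1\le i<d$. Then the Jacobian of
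\begin{equation}\label{eq:curve}
y^p=b\,x^{a_0}(x-\alpha_1)^{a_1}\cdots(x-\alpha_d)^{a_d}
\end{equation}
has bounded Selmer corank over $K_\infty$.
\end{lthm}

All three are deduced from the following criterion, whose notation is explained in \S\ref{sec:notation}.

\begin{lthm}[Theorem~\ref{thm:criterion}]\label{thmD}
Let $K\supset\mu_p$ be a CM field such that $K_\infty/K$ has $\mu$-invariant zero, and let $F=K^+$. Let $T$ be an admissible lattice over $F$ such that $G_K$ acts trivially on $\oT$. If $\oW_\sigma\cap\oT^{\,c=-1}=0$ for every $\sigma$, then $\dim H^1_f(F_{(n)},T[1/p])$ is bounded.
\end{lthm}

To prove it, we twist by a cyclotomic character $\chi$ of large order rather than pass to $F_\infty$. The methods of Tate \cite{Tate} and Sen \cite{Sen} let us attach coordinates to a local cohomology class. We show that, up to an error that tends to zero, the coordinates of a Selmer class can be read off from its reduction modulo the uniformizer of the coefficient ring of $T$, and that they lie in the subspaces $W_\sigma$. On the other hand, the reduction of a global class is almost odd when $\mu=0$. The hypothesis of Theorem~\ref{thmD} makes these two constraints incompatible.

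We do not prove the conjectures of Mazur and Greenberg in general. The method needs a residually reducible representation, and we have not made the bounds explicit.

\section{Notation}\label{sec:notation}

The valuation of a vector or matrix over $\Cp$ is the least valuation of its entries. For a real number $r$, the notation $a\equiv b\pmod{p^r}$ means $v(a-b)\ge r$. Let $\kappa$ be the cyclotomic character, which we take to have Hodge--Tate weight $1$. We fix a complex conjugation $c\in G_\QQ$. All cohomology is continuous.

Let $\cE\subset\Cp$ be a finite extension of $\Qp$, with ring of integers $\cO$ and uniformizer $\varpi$. Unadorned tensor products are taken over $\Zp$. Galois groups act trivially on coefficient rings.

\begin{defn}
Let $k$ be a finite extension of $\Qp$ and let $\bC$ be the completion of $\bar k$.
\begin{itemize}
\item An admissible lattice over $k$ is a finite free $\cO$-module $T$ with a continuous action of $G_k$ such that $V=T[1/p]$ is de Rham with weights in $\{0,1\}$. We put $\oT=\Fpbar\otimes_\cO T$.
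\item A continuous field isomorphism $\iota:\bC\to\Cp$ induces maps $\bC\otimes\cE\to\Cp$ and $\bC\otimes V\to\Cp\otimes_\cE V$, also denoted by $\iota$. We let $W_\iota$ be the image of the weight one part of $\bC\otimes V$.
\item We let $\oW_\iota\subset\oT$ be the reduction of $W_\iota\cap(\cO_{\Cp}\otimes_\cO T)$.
\end{itemize}
\end{defn}

\begin{defn}
An admissible lattice over a number field $F$ is a finite free $\cO$-module with a continuous action of $G_F$ that is unramified almost everywhere and admissible at the primes above $p$. An embedding $\sigma:\Qbar\to\Cp$ determines a place of $\Qbar$ and an isomorphism $\iota$ from the completion at this place to $\Cp$. We write $W_\sigma=W_\iota$ and $\oW_\sigma=\oW_\iota$.
\end{defn}

By transport of structure,
\begin{equation}\label{eq:transport}
W_{\sigma g}=g^{-1}W_\sigma\qquad(g\in G_F).
\end{equation}
If $\chi$ is a character with values in the ring of integers $\cO'$ of a finite extension $\cE'\subset\Cp$ of $\cE$, we write $T(\chi)=T\otimes_\cO\cO'(\chi)$ and $V(\chi)=T(\chi)[1/p]$.

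\begin{remark}\label{rk:BK}
We use two facts about the groups $H^1_f$ of \cite{BK}.
\begin{itemize}
\item[(a)] If $V$ is de Rham, then $H^1_f(k,V)$ maps to zero in $H^1(k,\bC\otimes V)$. Indeed, the extension attached to a class in $H^1_f$ is de Rham, hence Hodge--Tate, hence split over $\bC$.
\item[(b)] For an abelian variety $A$ over a number field $L$, the lattice $T_pA$ is admissible, and $\dim H^1_f(L,V_pA)$ is the corank of $\Sel_{p^\infty}(A/L)$. This dimension cannot decrease when $L$ is enlarged.
\end{itemize}
\end{remark}

\section{Coordinates on the local cohomology of a ramified character}\label{sec:coord}

Let $k/\Qp$ be finite. We write $k_n=k(\mu_{p^n})$ for $n\le\infty$ and $H=G_{k_\infty}$, so that $\bC^H$ is the completion $\kh$. Fix $\eta\in\Zp[\mu_{p^\infty}]$ whose valuation $\delta=v(\eta)$ satisfies $0<\delta\le1/(2p)$. The first lemma collects consequences of Tate's work.

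\begin{lemma}\label{lem:Tate}\hfill
\begin{itemize}
\item[(a)] For all large $m$, we have $\eta\in k_m$, the character $\kappa$ maps $\Gal(k_\infty/k_m)$ onto $1+p^m\Zp$, and $\eta\cO_{k_n}\subset\cO_{k_m}[\mu_{p^n}]$ for all $n\ge m$.
\item[(b)] If $P$ is a finite free $\cO_\bC$-module with a continuous semilinear action of $H$, then $\eta$ kills $H^1(H,P)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite[\S3.2, Proposition~9 and its proof]{Tate}, the valuation of the different of $k_m/\Qp(\mu_{p^m})$ tends to $0$, and $\eta$ is the trace of an integer of any given finite extension of $k_\infty$.

For large $m$, the fields $k_m$ and $\Qp(\mu_{p^\infty})$ are linearly disjoint over $\Qp(\mu_{p^m})$. Let $(b_i)$ be a basis of $\cO_{k_m}$ over $\Zp[\mu_{p^m}]$, with dual basis $(b_i^*)$. Then $\eta b_i^*\in\cO_{k_m}$ for large $m$. Every $z\in\cO_{k_n}$ equals $\sum_i\Tr_{k_n/\Qp(\mu_{p^n})}(zb_i)\,b_i^*$. This gives (a).

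Let $x:H\to P$ be a cocycle. Choose an open normal subgroup $H'$ with $x(H')\subset p\eta P$, and an integer $a$ of its fixed field with trace $\eta$. Put $b=-\sum_h h(a)x(h)$, where $h$ runs over representatives of $H/H'$. The cocycle relation gives $\eta x=\partial b+p\eta x_1$ for a cocycle $x_1:H\to P$. Iterating and summing the resulting series proves (b).
\end{proof}

For the rest of this section, $m\ge1$ is as in Lemma~\ref{lem:Tate}(a) and $n\ge2m$. Let $\gamma$ be a topological generator of $\Gal(k_\infty/k_m)$, and let $\chi$ be a character of this group of order $p^{n-m}$. We take $\cE'$ to contain the values of $\chi$ and all conjugates of $k_m$. The letter $s$ runs over the $\Qp$-embeddings $k_m\to\cE'$.

\begin{lemma}\label{lem:log}
If $w\in\cO_{k_n}^\times$, then $\log w\in k_{n-1}+\eta^{-2p}\cO_{k_n}$.
\end{lemma}

\begin{proof}
Write $\eta w=\sum a_j\xi_j$ with $a_j\in\cO_{k_m}$ and $\xi_j\in\mu_{p^n}$. The element $w'=\eta^{-p}\sum a_j^p\xi_j^p$ lies in $k_{n-1}$, and $w^p=w'(1+y)$ with $v(y)\ge1-p\delta\ge1/2$. For $j\ge2$, we have $v(j)\le j/2$, so that
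\[
v(y^j/j)\ge2(1-p\delta)+\frac{j-2}2-\frac j2=1-2p\delta.
\]
Hence $v(\log(1+y))\ge1-2p\delta$. It remains to divide the identity $p\log w=\log w'+\log(1+y)$ by $p$.
\end{proof}

\begin{lemma}\label{lem:lambda}
There exist $\cE'$-linear maps $\lambda_s^\pm:\kh\otimes\cE'\to\cE'$ with the following properties.
\begin{itemize}
\item[(a)] For $a\in k_m$ and $g\in G_{k_m}$, we have $\lambda_s^\pm(az)=s(a)\lambda_s^\pm(z)$ and $\lambda_s^\pm(gz)=\chi(g)^{\pm1}\lambda_s^\pm(z)$.
\item[(b)] If $z\in\cO_{\kh}\otimes\cO'$, then $v(\lambda_s^\pm(z))\ge-\delta$.
\item[(c)] Let $Z$ be the space of $z\in k_n\otimes\cE'$ with $\chi(\gamma)\gamma z=z$. For $z\in Z$ and $w\in k_n$,
\[
\Tr_{k_n/\Qp}(zw)=p^m\sum_s\lambda_s^-(z)\lambda_s^+(w).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $R:k_\infty\to k_m$ be the normalized trace. It kills every $p$-power root of unity outside $\mu_{p^m}$. By Lemma~\ref{lem:Tate}(a), it maps $\cO_{k_\infty}$ into $\eta^{-1}\cO_{k_m}$, and so it extends to $\kh$ by continuity.

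Put $G=\Gal(k_n/k_m)$ and $G_0=\Gal(k_n/k_{n-m})$. If $\zeta$ is a primitive $p^n$-th root of unity, then $g\mapsto g\zeta/\zeta$ is an isomorphism $G_0\to\mu_{p^m}$, and every isomorphism arises in this way. For each $s$, we may therefore choose $\zeta=\zeta_s$ such that $\chi(g)s(g\zeta/\zeta)=1$ for all $g\in G_0$. Define
\[
\lambda_s^\pm(z)=\sum_{g\in G/G_0}\chi(g)^{\pm1}\,s\bigl(R(z\cdot g\zeta^{\pm1})\bigr)\qquad(z\in\kh)
\]
and extend linearly. By the choice of $\zeta$, each term depends only on the coset of $g$. Properties (a) and (b) follow at once.

Let $e_s\in k_m\otimes\cE'$ be the idempotent attached to $s$, and put
\[
z_s=e_s\sum_{g\in G/G_0}\chi(g)\,g\zeta_s\in Z.
\]
Only the trivial coset contributes to $\lambda_s^-(\zeta_s)$, so $\lambda_s^-(\zeta_s)=1$. Thus $\lambda_s^-(z_s)=p^{n-2m}$, while $\lambda_{s'}^-(z_s)=0$ for $s'\ne s$. The normal basis theorem gives $\dim Z=[k_m:\Qp]$, so the $z_s$ form a basis of $Z$. Finally, $\Tr_{k_n/\Qp}(z_sw)=p^{n-m}\lambda_s^+(w)$ by definition, which is (c) for $z=z_s$.
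\end{proof}

Let $y\in H^1(k_m,\cE'(\chi))$. There is a unique $z\in Z$, the dual exponential of $y$, such that
\begin{equation}\label{eq:dualexp}
y=z\log\kappa\quad\text{in }H^1(k_m,\bC\otimes\cE'(\chi)).
\end{equation}
The restriction of $y$ to $G_{k_n}$ is a homomorphism, and
\begin{equation}\label{eq:reciprocity}
y(\rec(w))=\pm\Tr_{k_n/\Qp}(z\log w)\qquad(w\in\cO_{k_n}^\times).
\end{equation}
Here $\rec$ is the reciprocity map of $k_n$, and the sign depends on its normalization. For both statements, see \cite[Chapter~II, Proposition~1.2.3 and Theorem~1.4.1]{Kato93}.

\begin{defn}
The coordinates of $y$ are the elements $u_s(y)=\lambda_s^-(z)\log\kappa(\gamma)$ of $\cE'$.
\end{defn}

\begin{proposition}\label{prop:coord}
If $g$ lies in the inertia group of $k_n$, then
\[
v(y(g))\ge\min_s v(u_s(y))-(2p+1)\delta.
\]
\end{proposition}

\begin{proof}
Since $\chi$ is non-trivial on $\Gal(k_n/k_{n-1})$, Lemma~\ref{lem:lambda}(a) shows that $\lambda_s^+$ vanishes on $k_{n-1}$. Lemmas~\ref{lem:log} and~\ref{lem:lambda}(b) then give $v(\lambda_s^+(\log w))\ge-(2p+1)\delta$ for every unit $w$ of $k_n$. The image of $g$ in $G_{k_n}^{\mathrm{ab}}$ is $\rec(w)$ for such a unit. As $v(\log\kappa(\gamma))=m$, we conclude by \eqref{eq:reciprocity} and Lemma~\ref{lem:lambda}(c).
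\end{proof}

\section{Reductions of Bloch--Kato classes}

Let $T$ be an admissible lattice over $k$ such that $G_k$ acts trivially on $T/\varpi T$. Put $\nu=v(\varpi)$. If $\chi$ is a character of $\Gal(k_\infty/k_m)$ and $x\in H^1(k_m,T(\chi))$, we write $\bar x$ for the reduction of $x$ modulo $\varpi$. Its restriction to $H$ is a homomorphism. Note that $\varpi$ remains fixed when $\chi$ varies, so $\cO'/\varpi$ is far from being a field.

\begin{theorem}\label{thm:local}
Let $T^-$ be a direct summand of the $\cO$-module $T$ such that $\oW_\iota\cap\oT^-=0$ for all $\iota$. The following holds for all large $m$ and all characters $\chi$ of $\Gal(k_\infty/k_m)$ of finite order at least $p^m$. Suppose that $x\in H^1(k_m,T(\chi))$ maps into $H^1_f(k_m,V(\chi))$ and that
\[
\bar x\in H^1\bigl(k_m,(T^-/\varpi T^-)(\chi)\bigr).
\]
Then $\bar x(g)\equiv0\pmod{p^{\nu/2}}$ for every $g$ in the inertia group of $k_\infty$.
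\end{theorem}

To prepare for the proof, we choose $\eta$ as in \S\ref{sec:coord} with
\begin{equation}\label{eq:delta}
(2p+7)\delta\le\nu/2.
\end{equation}
We identify $T$ with $\cO^d$ and denote the action by $\rho:G_k\to\mathrm{GL}_d(\cO)$.

\begin{lemma}\label{lem:periods}
There exist a matrix $\Omega\in M_d(\cO_\bC\otimes\cO)$, a matrix $B$ over $\cO_{\kh}\otimes\cO$ with $d$ columns, and an integer $N\ge1$ with the following properties.
\begin{itemize}
\item[(a)] The matrix $\Omega-\eta$ is divisible by $1\otimes\varpi$, and $h(\Omega)=\Omega\rho(h)$ for $h\in H$.
\item[(b)] The matrix $\Pi=B\Omega$ satisfies $g(\Pi)=\Pi\rho(g)$ for $g\in G_k$.
\item[(c)] For every $\iota$, if $u\in\Cp^d$ satisfies $v(\iota(\Pi)u)\ge N-1$, then $u\in W_\iota+p\cO_{\Cp}^d$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H$ act on $M_d(\cO_\bC\otimes\cO)$ by $Y\mapsto h(Y)\rho(h)^{-1}$. The map $h\mapsto(\rho(h)^{-1}-1)/\varpi$ is a cocycle. By Lemma~\ref{lem:Tate}(b), its product with $\eta$ is the coboundary of some $Y$. Then $\Omega=\eta-\varpi Y$ satisfies (a). Since $\delta<\nu$, it is invertible in each factor of $\bC\otimes\cE$.

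Let the rows of $\Pi$ generate the module of $G_k$-equivariant $(\bC\otimes\cE)$-linear forms on $\bC\otimes V$. Then (b) holds, and the kernel of $\Pi$ is the weight one part. Hence $\iota(\Pi)$ has kernel $W_\iota$. The matrix $B=\Pi\Omega^{-1}$ is fixed by $H$, and it is integral after we multiply $\Pi$ by a power of $p$.

For a single $\iota$, property (c) holds for all large $N$. There are finitely many $G_k$-orbits of isomorphisms $\iota$, and $(\iota g)(\Pi)=\iota(\Pi)\rho(g)$. So one $N$ works for all $\iota$.
\end{proof}

From now on, $m$ is large enough that Lemma~\ref{lem:Tate}(a) holds, that $v(\zeta-1)\le\delta$ for $\zeta$ of order $p^m$, and that $B$ is congruent modulo $p^N$ to a matrix $B_0$ over $\cO_{k_m}\otimes\cO$. Let $\chi$ have order $p^{n-m}\ge p^m$. We may enlarge $\cE'$ as in \S\ref{sec:coord}.

\begin{proposition}\label{prop:compare}
Let $x:G_{k_m}\to T(\chi)$ and $y:G_{k_m}\to\cO'(\chi)^d$ be cocycles that are congruent modulo $\varpi$. Suppose that $x$ becomes a coboundary in $\bC\otimes V(\chi)$. If $\iota$ extends $s$, then the vector $u_s(y)\in\cE'^{\,d}$ is congruent modulo $p^{\nu-5\delta}$ to an element of $W_\iota$.
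\end{proposition}

\begin{proof}
Put $\cA=\cO_\bC\otimes\cO'$ and $\lambda=\lambda_s^-$. The group $G_{k_m}$ acts on $\cA^d$ in two ways,
\[
g*a=\chi(g)\rho(g)g(a),\qquad g\cdot a=\chi(g)g(a),
\]
which agree modulo $\varpi$. By Lemma~\ref{lem:lambda}(a),
\begin{equation}\label{eq:invariant}
\lambda(\gamma\cdot w-w)=0\quad\text{for every vector $w$ over }\kh\otimes\cE'.
\end{equation}

We first descend both cocycles to $\Gal(k_\infty/k_m)$. By Lemma~\ref{lem:Tate}(b), there is $r\in\cA^d$ with $\eta x(h)=h*r-r$ for $h\in H$. The cocycle $h\mapsto\eta y(h)-(h\cdot r-r)$ on $H$ takes values in $\varpi\cA^d$. Its product with $\eta$ is therefore $h\mapsto\varpi(h\cdot r_1-r_1)$ for some $r_1\in\cA^d$. Put $r_2=\eta r+\varpi r_1$ and
\[
x'(g)=\eta^2x(g)-\eta(g*r-r),\qquad y'(g)=\eta^2y(g)-(g\cdot r_2-r_2).
\]
These are cocycles on $G_{k_m}$ for the two actions. They vanish on $H$ and are congruent modulo $\varpi\cA^d$.

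Let $a=x'(\gamma)$ and $b=y'(\gamma)$. They are invariant under $H$ for the respective actions. By Lemma~\ref{lem:periods}(a), the vectors $\Omega a$ and $\eta b$ have entries in $\cA^H=\cO_{\kh}\otimes\cO'$, and their difference is divisible by $\varpi$. By \eqref{eq:dualexp}, the cocycle $y'-\eta^2z\log\kappa$ is a coboundary. As it vanishes on $H$, it is the coboundary of an $H$-invariant vector. So \eqref{eq:invariant} gives $\lambda(b)=s(\eta)^2u_s(y)$. Setting $u'=\lambda(\Omega a)$, we obtain from Lemma~\ref{lem:lambda}(b) that
\begin{equation}\label{eq:uprime}
v(u')\ge-\delta,\qquad u'\equiv s(\eta)^3u_s(y)\pmod{p^{\nu-\delta}}.
\end{equation}

We now use the hypothesis on $x$. It implies that $a=\gamma*w-w$ for some $w\in\cA[1/p]^d$ that is invariant under the $*$-action of $H$. By Lemma~\ref{lem:periods}(b), the vector $\Pi w$ is fixed by $H$ and $\Pi a=\gamma\cdot(\Pi w)-\Pi w$. Hence
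\[
\lambda(B\Omega a)=\lambda(\Pi a)=0.
\]
On the other hand, $\lambda(B_0\Omega a)=\iota(B_0)u'$ by Lemma~\ref{lem:lambda}(a). Since $B\equiv B_0$ modulo $p^N$, it follows that $v(\iota(B)u')\ge N-\delta$.

Put $u''=\iota(\Omega)^{-1}u'$. Then $\iota(\Pi)u''=\iota(B)u'$, so $u''\in W_\iota+p\cO_{\Cp}^d$ by Lemma~\ref{lem:periods}(c). Because $\iota(\Omega)\equiv s(\eta)\pmod{p^\nu}$, we have $v(u'')\ge-2\delta$ and
\[
u'\equiv s(\eta)u''\pmod{p^{\nu-2\delta}}.
\]
Thus $u'$ is congruent modulo $p^{\nu-2\delta}$ to an element of $W_\iota$. The proposition follows on dividing the congruence in \eqref{eq:uprime} by $s(\eta)^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By local duality, $H^2(k_m,\cO'(\chi))$ is killed by $t=\chi(\gamma)-\kappa(\gamma)$, and $v(t)\le\delta$. So $t\bar x$ lifts to a cocycle $y$ with values in $T^-\otimes_\cO\cO'$, where $G_{k_m}$ acts through $\chi$ alone. We can represent $tx$ by a cocycle that is congruent to $y$ modulo $\varpi$. By Remark~\ref{rk:BK}(a), Proposition~\ref{prop:compare} applies to this pair.

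The vector $u_s(y)$ lies in $\Cp\otimes_\cO T^-$. If its valuation were less than $\nu-5\delta$, a multiple of it would reduce to a non-zero element of $\oW_\iota\cap\oT^-$. Hence $v(u_s(y))\ge\nu-5\delta$ for all $s$. By Proposition~\ref{prop:coord}, we have $v(y(g))\ge\nu-(2p+6)\delta$ for $g$ in the inertia group of $k_\infty$. Since $t\bar x(g)$ is the reduction of $y(g)$, the theorem follows from \eqref{eq:delta}.
\end{proof}

\section{A criterion for bounded Selmer corank}

In this section, $K$ is a CM field containing $\mu_p$ such that $K_\infty/K$ has $\mu$-invariant zero, and $F=K^+$. We put $K_m=K(\mu_{p^m})$ and $F_m=K_m^+$. Up to renumbering, these are the layers of $K_\infty/K$ and $F_\infty/F$.

Let $S$ be a finite set of places of $F$ containing those above $p\infty$. Let $X$ be the Galois group of the maximal abelian extension of $K_\infty$ of exponent $p$ that is unramified outside $S$. Let $I\subset X$ be generated by the inertia groups above $p$. The following lemma is classical.

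\begin{lemma}\label{lem:Kummer}
The groups $X/I$ and $(1+c)X$ are finite.
\end{lemma}

\begin{proof}
As $\mu=0$, the $p$-ranks of the class groups of the $K_m$ are bounded, and the maximal unramified quotient of $X$ is finite. Only finitely many finite primes of $K_\infty$ lie above $S$, and those not dividing $p$ have cyclic inertia group in $X$. Hence $X/I$ is finite.

Let $U\subset K_\infty^\times/K_\infty^{\times p}$ be the Kummer dual of $X$. Its quotient by the image of the $S$-units is the $p$-torsion of the $S$-class group of $K_\infty$, which is finite. The $S$-units modulo the units form a torsion-free group of finite rank. So the image of the units has finite index in $U$.

If $w$ is a unit, then $w/c(w)$ is a root of unity, and hence a $p$-th power in $K_\infty$. For $g\in X$, the Kummer pairing therefore satisfies
\[
\langle cg,w\rangle=c\langle g,c(w)\rangle=\langle g,w\rangle^{-1}.
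\]
Thus $(1+c)X$ annihilates a subgroup of finite index in $U$, and so it is finite.
\end{proof}

We are ready to prove Theorem~\ref{thmD}.

\begin{theorem}\label{thm:criterion}
Let $T$ be an admissible lattice over $F$ such that $G_K$ acts trivially on $\oT$. If $\oW_\sigma\cap\oT^{\,c=-1}=0$ for every $\sigma$, then $\dim H^1_f(F_n,V)$ is bounded as $n\to\infty$.
\end{theorem}

\begin{proof}
Let $T^\pm$ be the eigenspaces of $c$, and take $S$ to contain the primes at which $T$ is ramified. Choose a place of $\Qbar$ over each of the finitely many primes of $K_\infty$ above $p$. Fix $m$ such that these primes are totally ramified in $K_\infty/K_m$ and such that Theorem~\ref{thm:local} holds at each of the chosen places, with $k$ the completion of $K$.

Let $\Gamma=\Gal(K_\infty/K_m)\cong\Gal(F_\infty/F_m)$, with topological generator $\gamma$. After extension of scalars, $H^1_f(F_n,V)$ is the direct sum of the spaces $H^1_f(F_m,V(\chi))$ over the characters $\chi$ of $\Gal(F_n/F_m)$. It is therefore enough to show that $H^1_f(F_m,V(\chi))=0$ when the order of $\chi$ is large.

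By Lemma~\ref{lem:Kummer}, there is an integer $\ell$ such that $(\gamma-1)^\ell$ kills both $X/I$ and $(1+c)X$. Let $\chi$ have order at least $p^m$, put $t=\chi(\gamma)-1$, and take $\cO'$ to contain an element $\beta$ of valuation $\nu/2$. Let $\cS$ be the preimage of $H^1_f(F_m,V(\chi))$ in $H^1(G_{F_m,S},T(\chi))$. It is a saturated submodule of a finitely generated $\cO'$-module.

Let $x\in\cS$. The restriction of $\bar x$ to $K_\infty$ is a homomorphism $f:X\to T(\chi)/\varpi$ satisfying
\[
f((\gamma-1)g)=tf(g),\qquad f(cg)=cf(g).
\]
By the choice of $\ell$, we have $t^\ell(1+c)f=0$. By inflation--restriction, for any subquotient of $T(\chi)/\varpi$, the kernel of restriction from $F_m$ to $K_\infty$ on $H^1$ is killed by $t$. Hence $t^{\ell+1}$ kills the $T^+$-component of $\bar x$.

Theorem~\ref{thm:local} now applies to $t^{\ell+1}x$, and shows that $t^{\ell+1}f$ vanishes modulo $\beta$ on $I$. Since $(\gamma-1)^\ell X\subset I$, the map $t^{2\ell+1}f$ vanishes modulo $\beta$ on all of $X$. So $t^{2\ell+2}x$ maps to zero in $H^1(G_{F_m,S},T(\chi)/\beta)$. As $\cS$ is saturated, we have shown that
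\[
t^{2\ell+2}\cS\subset\beta\cS.
\]
If the order of $\chi$ is large, then $(2\ell+2)v(t)<\nu/2$, and $\cS$ must be torsion.
\end{proof}

\begin{corollary}\label{cor:CM}
Let $T$ be an admissible lattice over $K$ such that $G_K$ acts trivially on $\oT$. If $\oW_\sigma\cap\oW_{\sigma c}=0$ for every $\sigma$, then $\dim H^1_f(K_n,V)$ is bounded as $n\to\infty$.
\end{corollary}

\begin{proof}
Consider $\Ind_K^FT=T\oplus cT$. By \eqref{eq:transport}, its subspace attached to $\sigma$ is $W_\sigma\oplus cW_{\sigma c}$. Its $(-1)$-eigenspace for $c$ consists of the vectors $a-ca$ with $a\in T$. So it satisfies the hypothesis of Theorem~\ref{thm:criterion}, and we conclude by Shapiro's lemma.
\end{proof}

\section{Abelian varieties with a rational canonical subgroup}

\begin{defn}
Let $A$ be an abelian variety over a number field, and take $T=T_pA$. A subgroup $\Phi\subset A[p]$ is canonical at $\sigma$ if $\oW_\sigma=\Fpbar\otimes\Phi$.
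\end{defn}

The space $W_\sigma$ is the kernel of the Hodge--Tate map, so this notion depends only on the pair $(\sigma A,\sigma\Phi)$ over $\Cp$.

If $F$ is as in Theorem~\ref{thmA}, the cyclotomic $\mu$-invariant of $F(\mu_p)$ vanishes. This is \cite{FW} when $F$ is abelian, and the vanishing ascends Galois $p$-extensions by \cite{Iwasawa}. Theorem~\ref{thmA} is thus contained in the following statement.

\begin{theorem}\label{thm:canonical}
Let $F$ be a totally real field such that the cyclotomic $\mu$-invariant of $F(\mu_p)$ is zero. Let $A/F$ have a polarization of degree prime to $p$, and suppose that $\Phi\subset A(F)[p]$ is canonical at every $\sigma$. Then $A$ has bounded Selmer corank over $F_\infty$.
\end{theorem}

\begin{proof}
Put $K=F(\mu_p)$. We may replace $F$ by $K^+$. For reasons of weight, $W_\sigma$ is Lagrangian for the Weil pairing. So $\Phi$ is Lagrangian as well, and $A[p]/\Phi\cong\Hom(\Phi,\mu_p)$.

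Choose a basis $(e_i,e_j')$ of $T_pA$ in which the $e_i$ lift a basis of $\Phi$. As $\Phi$ is canonical, $W_\sigma$ is spanned by vectors $e_i+\sum_jX_{ij}^\sigma e_j'$ with $v(X_{ij}^\sigma)>0$. Let $\sigma$ run over representatives of the finitely many $G_F$-orbits of embeddings. Choose $\cE$ so ramified that $v(\varpi)\le1/2$ and $v(\varpi)<v(X_{ij}^\sigma)$ for these $\sigma$ and all $i,j$.

Let $T$ be the $\cO$-lattice spanned by the $\varpi^{-1}e_i$ and the $e_j'$. For $g\in G_F$, we have
\[
(g-1)\varpi^{-1}e_i\in p\varpi^{-1}T_pA,\qquad
(g-\kappa(g))e_j'\in pT_pA+\sum_i\Zp e_i.
\]
Both right-hand sides lie in $\varpi T$. Hence $T$ is stable under $G_F$, the group $G_K$ acts trivially on $\oT$, and $\oT^{\,c=-1}$ is spanned by the $e_j'$. For the chosen $\sigma$, the space $\oW_\sigma\subset\oT$ is spanned by the $\varpi^{-1}e_i$. By \eqref{eq:transport}, the same is true for all $\sigma$. We conclude by Theorem~\ref{thm:criterion}.
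\end{proof}

We next make the hypothesis explicit. Let $E$ be an elliptic curve over $\cO_{\Cp}$ with supersingular reduction, and let $X$ be a parameter of its formal group $\widehat E$. The degree of a finite subgroup $\Phi\subset E[p^\infty]$ is
\[
\deg\Phi=\sum_{0\ne P\in\Phi}v(X(P)).
\]
It is the valuation of the linear coefficient of the isogeny $E\to E/\Phi$. In particular, it is additive under composition of isogenies, and $\deg E[p]=1$.

The points of $E[p]$ at which $v(X)$ is not minimal form a proper subgroup. So at least $p$ of the $p+1$ subgroups of order $p$ have minimal degree. Their $p+1$ degrees add up to $1$, which gives the following.
\begin{itemize}
\item[$(*)$] If a subgroup of order $p$ has degree $\theta>1/(p+1)$, then all the others have degree $(1-\theta)/p$.
\end{itemize}
Such a subgroup is the canonical subgroup of Lubin and Katz \cite[Chapter~3]{Katz}. The next lemma is known from the comparison of the Lubin--Tate and Drinfeld towers by Faltings \cite{Faltings} and Fargues \cite{FGL}. We give the proof because we need it in the full range.

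\begin{lemma}\label{lem:canonical}
If $\Phi\subset E[p]$ has order $p$ and degree $\theta>1/(p+1)$, then the kernel of the Hodge--Tate map of $E$ reduces to $\Fpbar\otimes\Phi$.
\end{lemma}

\begin{proof}
Through the Weil pairing, each $e\in T_pE$ defines a homomorphism $f_e=h(e)X+\cdots$ from $\widehat E$ to $\widehat{\mathbb G}_m$, and $h$ is the Hodge--Tate map \cite[\S4]{Tate}. Suppose that $e$ is primitive, and let $\Phi_n$ be generated by its image in $E[p^n]$.

The zeros of $f_e$ are simple, and they are the points of $\bigcup_n\Phi_n$. The values of $f_e$ include $\zeta-1$ for all $\zeta\in\mu_{p^\infty}$, so the valuations of its coefficients have infimum $0$. The Newton polygon of $f_e$ now gives
\[
v(h(e))=\lim_n\deg\Phi_n=\sum_{n\ge1}\theta_n,
\]
where $\theta_n$ is the degree of $\Phi_n/\Phi_{n-1}\subset E/\Phi_{n-1}$.

In $E/\Phi_n$, the image of $(E/\Phi_{n-1})[p]$ has degree $1-\theta_n$ and differs from $\Phi_{n+1}/\Phi_n$. If $\theta_n<p/(p+1)$, then $(*)$ gives $\theta_{n+1}=\theta_n/p$. Therefore
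\[
v(h(e))=\frac{p\,\theta_1}{p-1}\quad\text{whenever}\quad\theta_1<\frac p{p+1}.
\]

Take a basis $e_1,e_2$ of $T_pE$ in which $e_1$ lifts a generator of $\Phi$. By $(*)$, we have $v(h(e_2))=(1-\theta)/(p-1)$. If $\theta<p/(p+1)$, then $v(h(e_1))=p\theta/(p-1)$. Otherwise, $v(h(e_1))\ge\theta\ge p/(p+1)$. In both cases $v(h(e_1))>v(h(e_2))$, which proves the lemma.
\end{proof}

\begin{remark}\label{rk:Fargues}
Let $A/\cO_{\Cp}$ be an abelian scheme of dimension $g$, and let $\Phi\subset A[p]$ be a finite flat subgroup of order $p^g$. Suppose that its Cartier dual has degree $w<(p-2)/(p-1)$ in the sense of \cite{Fargues}. Then $\Phi$ is canonical. Indeed, the Hodge--Tate map vanishes modulo $p^{1-w}$ on lifts of points of $\Phi$, whereas its cokernel is killed by $p^{1/(p-1)}$ (Th\'eor\`eme~2 of op.\ cit.).
\end{remark}

We can now deduce Theorem~\ref{thmB}.

\begin{theorem}\label{thm:elliptic}
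Let $p\ge5$ and let $F$ be a real abelian field in which $p$ has ramification index $e\le p/3$. Let $E/F$ be potentially supersingular at all primes above $p$, with $E(\QQ^{\mathrm{ab}})[p]\ne0$. Then $E$ has bounded Selmer corank over $L_\infty$ for every abelian number field $L\supset F$.
\end{theorem}

\begin{proof}
Let $\Phi$ be a non-zero eigenspace of $c$ in $E(\QQ^{\mathrm{ab}})[p]$. It has order $p$ and is stable under $G_F$. Put $E'=E/\Phi$ and $\Phi'=E[p]/\Phi$. We claim that $\Phi$ and $\Phi'$ are both canonical at every $\sigma$.

Fix $\sigma$ and let $\theta\in(0,1)$ be the degree of $\Phi$, so that $\Phi'$ has degree $1-\theta$. Choose models of $E$ and $E'$ over $F$ whose invariant differentials correspond under the isogeny, and let $\Delta,\Delta'$ be their discriminants. Over $\Cp$, multiplying these differentials by $\Delta^{1/12}$ and $\Delta'^{\,1/12}$ gives N\'eron differentials. Hence $12\theta=v(\Delta'/\Delta)$.

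By a theorem of Coates, $\Delta^p/\Delta'$ is a twelfth power in $F$ (see \cite[Theorem~1.1]{DD}). Therefore
\[
\theta\equiv\frac{(p-1)v(\Delta)}{12}\pmod{\tfrac1e\ZZ}.
\]
Since $j(E)$ is integral at $\sigma$ and $1728\Delta=c_4^3-c_6^2$, we have $v(\Delta)=\min(3v(c_4),2v(c_6))$. It follows that $\theta$ lies in $\frac1{2e}\ZZ$ or in $\frac1{3e}\ZZ$. Both $\theta$ and $1-\theta$ are then at least $1/(3e)>1/(p+1)$, and the claim follows from Lemma~\ref{lem:canonical}.

Let $K=L(\Phi,\mu_p)$, which is abelian over $\QQ$, and let $\epsilon$ be the quadratic character of $K/K^+$. The group $G_{K^+}$ acts trivially on one of $\Phi,\Phi'$ and through $\epsilon$ on the other. After exchanging $E$ and $E'$ if necessary, it acts trivially on $\Phi$. Theorem~\ref{thm:canonical} then applies over $K^+$ both to $E$ and to the twist of $E'$ by $\epsilon$. The Selmer corank of $E$ over $K_n$ is the sum of the Selmer coranks of these two curves over $K_n^+$, so it is bounded.
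\end{proof}

\begin{remark}\label{rk:example}
On the curve $y^2+(1-t)xy-ty=x^3-tx^2$, the point $(0,0)$ has order $5$. Its invariants are
\[
c_4=t^4-12t^3+14t^2+12t+1,\qquad\Delta=t^5(t^2-11t-1).
\]
If $t=3+25r$ with $r$ integral, then $c_4\equiv-80\pmod{25}$ and $t^2-11t-1=-25(1+5r-25r^2)$. Thus $v(j)=1$ at each prime above $5$, and the reduction is potentially supersingular. This justifies the example in the introduction.
\end{remark}

\section{Proof of Theorem~\ref{thmC}}

Fix $a_0,\dots,a_d$ as in Theorem~\ref{thmC}. We first work over $\Cp$, where we may take $b=1$. The curve \eqref{eq:curve} is a cover of the line with group $G=\mu_p(\Cp)$, acting on $y$. It is totally ramified at the points $P_0,P_1,\dots,P_d,P_\infty$ above $0,\alpha_1,\dots,\alpha_d,\infty$. Its Jacobian $J$ has dimension $d(p-1)/2$.

The Tate module $T_pJ$ is free of rank $d$ over the discrete valuation ring $\Lambda=\Zp[G]/(\sum_{g\in G}g)$. If $\pi$ is a uniformizer of $\Lambda$, the classes of $P_i-P_\infty$ for $1\le i\le d$ form a basis of $J[\pi]$ (compare \cite[\S3]{Schaefer}). This identifies $T_pJ/\pi T_pJ$ with $\Fp^d$, up to a scalar depending on $\pi$.

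For a non-trivial character $\tau:G\to\Cp^\times$, let $W(\tau)$ be the image in $\Cp\otimes_{\Lambda,\tau}T_pJ$ of the kernel of the Hodge--Tate map. Its reduction $\oW(\tau)$ is a well-defined subspace of $\Fpbar^{\,d}$.

\begin{proposition}\label{prop:degenerate}
There is $M>0$ such that, if $v(\alpha_i/\alpha_{i+1})\ge M$ for all $1\le i<d$, then $\oW(\tau)\cap\oW(\tau^{-1})=0$ for all $\tau$.
\end{proposition}

\begin{proof}
The ratios $\alpha_i/\alpha_{i+1}$ are local coordinates on $\overline M_{0,d+2}$ at a point corresponding to a chain of $d$ lines. The stack of admissible $G$-covers with the given ramification is smooth, and it is proper and quasi-finite over $\overline M_{0,d+2}$ (see \cite{ACV}). Take an \'etale chart $U$ and a point $u_0\in U(\Cp)$ above the chain. The map $U\to\overline M_{0,d+2}$ is quasi-finite between smooth varieties of the same dimension, so it is open on $\Cp$-points. It thus suffices to prove the assertion for all $u$ near $u_0$.

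At $u_0$, the monodromy at the $i$-th node is given by $a_0+\dots+a_i$, which is non-zero modulo $p$. The cover is therefore a chain of $d$ smooth curves, each a $G$-cover of the line with three branch points. After shrinking $U$, the Jacobians $J_u$ form a principally polarized abelian scheme over $U$. The sections $P_i-P_\infty$ trivialize its $\pi$-torsion, which is finite \'etale.

The fibre $J_{u_0}$ is a product of $d$ abelian varieties with complex multiplication by $\ZZ[\mu_p]$. For each factor, exactly one of $\tau,\tau^{-1}$ belongs to the CM type. So $\Fp^d$ is a direct sum of $d$ lines, and at $u_0$ the spaces $\oW(\tau)$ and $\oW(\tau^{-1})$ are spanned by complementary sets of these lines.

It remains to see that $\oW(\tau)$ is constant near $u_0$. This is an instance of the continuity of the Hodge--Tate period map \cite[\S III.3]{Scholze}. We can check it directly because $J_{u_0}$ has good reduction. Fix an auxiliary level structure prime to $p$. In the Siegel moduli scheme and in its universal abelian scheme, the $\cO_{\Cp}$-points are open among the $\Cp$-points, and reduction modulo $p^N$ is locally constant. For $u$ close enough to $u_0$, depending on $N$, the abelian schemes $J_u$ and $J_{u_0}$ therefore agree modulo $p^N$, together with their $p^N$-torsion points.

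Modulo $p^N$, the Hodge--Tate map sends a torsion point, viewed as a character of the dual group scheme, to the pullback of the invariant differential of $\mathbb G_m$. Lift the identification of $p^N$-torsion points to a $\Lambda$-linear isomorphism of Tate modules. In suitable bases of differentials, the Hodge--Tate maps of $J_u$ and $J_{u_0}$ are then congruent modulo $p^N$. They have the same rank, so as $N\to\infty$ their kernels become arbitrarily close in the Grassmannian, and so do the $\tau$-components of the kernels. Nearby subspaces have the same reduction, which completes the proof.
\end{proof}

\begin{theorem}\label{thm:super}
Let $M$ be as in Proposition~\ref{prop:degenerate}. Let $K$ be an abelian number field, and let $b,\alpha_1,\dots,\alpha_d\in K^\times$ satisfy $v(\sigma(\alpha_i/\alpha_{i+1}))\ge M$ for all $\sigma$ and all $1\le i<d$. Then the Jacobian $J$ of \eqref{eq:curve} has bounded Selmer corank over $K_\infty$.
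\end{theorem}

\begin{proof}
We may assume that $K$ contains a primitive $p$-th root of unity $\zeta$. Fix a primitive $p$-th root of unity $\xi\in\Cp$ and put $\cO=\Zp[\xi]$. Let $\xi$ act on $T=T_pJ$ through the automorphism $y\mapsto\zeta y$. Then $T$ is an admissible lattice over $K$. The points $P_i$ and $P_\infty$ are $K$-rational, so $G_K$ acts trivially on $\oT$.

Given $\sigma$, let $\tau$ be the character with $\tau(\sigma\zeta)=\xi$. Then $\oW_\sigma$ is the space $\oW(\tau)$ of the curve with parameters $\sigma(\alpha_i)$. Since $c$ inverts $\zeta$, the space $\oW_{\sigma c}$ is the space $\oW(\tau^{-1})$ of the curve with parameters $\sigma c(\alpha_i)$. The proof of Proposition~\ref{prop:degenerate} shows that, as subspaces of $\Fpbar^{\,d}$, both are equal to their values at $u_0$. They therefore meet trivially. The $\mu$-invariant of $K_\infty/K$ vanishes by \cite{FW}, so Corollary~\ref{cor:CM} applies.
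\end{proof}

\end{document}
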